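\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quadratic congruences and linear equations in primes]{Roots of quadratic congruences, Gowers norms, and linear equations in primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an irreducible quadratic polynomial and let $\nu$ run over its roots modulo a prime $p$. We prove that the Weyl sums of $\nu/p$, as functions of $p$, are Gowers uniform of every order, with a power saving. Consequently the roots are jointly equidistributed along every linear pattern of primes of finite complexity.
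\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Z[x]$ be a quadratic polynomial, irreducible over $\mathbb{Q}$. A congruence condition on a prime $p$ decides whether $f$ has a root modulo $p$, but the position of that root seems to follow no rule. Its distribution is measured by the Weyl sums
$$
\rho_h(n):=\sum_{\nu\in\RR(n)}e\Bigl(\frac{h\nu}{n}\Bigr),\qquad \RR(n):=\{0\le \nu<n\,:\ n\mid f(\nu)\}.
$$
Hooley \cite{Ho} found cancellation in these sums as $n$ runs over all integers. For prime moduli, Duke, Friedlander and Iwaniec \cite{DFI} (negative discriminants) and T\'oth \cite{To} (positive discriminants) proved that
\begin{equation}\label{DFI}
\sum_{p\le X}\rho_h(p)=o\bigl(\pi(X)\bigr)\qquad(h\neq0),
\end{equation}
so that the fractions $\nu/p$ are equidistributed in $[0,1)$. Ngo \cite{Ng} sharpened the estimates behind T\'oth's theorem, and Grimmelt and Merikoski \cite{GM} obtained uniformity in $f$. See also \cite{GMPP} for recent work on quadratic polynomials.

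The estimate \eqref{DFI} concerns one prime at a time. It does not tell us whether the roots modulo several primes are \textit{independent} when these primes satisfy additive relations, for instance when $p_1+p_2+p_3=N$, or when they form an arithmetic progression. The first case requires cancellation in $\sum_{p\le X}\rho_h(p)e(p\alpha)$, which, as far as we know, has not been established even for $\alpha=\sqrt2$. The general case is governed by the \textit{Gowers norms}. Write $\Delta_kg(n):=g(n)\overline{g(n+k)}$ and, for a positive integer $X$, put
$$
\|g\|_{U^s[X]}^{2^s}:=\frac1{X^{s+1}}\sum_{n,k_1,\dots,k_s\in\Z}\Delta_{k_1}\cdots\Delta_{k_s}\bigl(g1_{[1,X]}\bigr)(n).
$$
We settle the question for all orders $s$, and we save a power of $X$.

\begin{theorem}\label{main}
For every integer $s\ge2$ there is an effective $\delta=\delta(s)>0$ such that, for every irreducible quadratic $f\in\Z[x]$, one has
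$$
\|\Lambda\rho_h\|_{U^s[X]}\ll_{f,s}X^{-\delta}
\qquad\text{and}\qquad
\|\mu\rho_h\|_{U^s[X]}\ll_{f,s}X^{-\delta},
$$
uniformly for integers $X\ge2$ and $1\le|h|\le X^\delta$.
\end{theorem}

In particular, the roots do not correlate with any polynomial phase.

\begin{corollary}\label{phases}
For every $k\ge1$ there is $\delta=\delta(k)>0$ such that
$$
\sum_{p\le X}\rho_h(p)\,e\bigl(\phi(p)\bigr)\ll_{f,k}X^{1-\delta},
$$
uniformly for $1\le|h|\le X^\delta$ and for all real polynomials $\phi$ of degree at most $k$.
\end{corollary}

To state the independence of the roots, define, for an interval $I\subset[0,1)$,
$$
\Lambda_{f,I}(n):=\Lambda(n)\,\#\{\nu\in\RR(n)\,:\ \nu/n\in I\},\qquad \Lambda_f:=\Lambda_{f,[0,1)}.
$$
These functions are taken to be zero for $n\le0$.

\begin{theorem}\label{patterns}
Let $k\ge2$. Let $\ell_1,\dots,\ell_k$ be non-zero, pairwise non-proportional linear forms in $r$ variables with integer coefficients, and let $f_1,\dots,f_k\in\Z[x]$ be irreducible quadratics. There is $\delta=\delta(k,r)>0$ such that
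\begin{multline}\label{indep}
\sum_{\bn\in\mathcal K\cap\Z^r}\ \prod_{i=1}^k\Lambda_{f_i,I_i}\bigl(\ell_i(\bn)+b_i\bigr)\\
=|I_1|\cdots|I_k|\sum_{\bn\in\mathcal K\cap\Z^r}\ \prod_{i=1}^k\Lambda_{f_i}\bigl(\ell_i(\bn)+b_i\bigr)+O\bigl(X^{r-\delta}\bigr)
\end{multline}
for all $X\ge 2$, all convex sets $\mathcal K\subset[-X,X]^r$, all integers $|b_i|\le X$ and all intervals $I_i\subset[0,1)$. The implied constant depends only on the $\ell_i$ and the $f_i$.
\end{theorem}

If $f$ has discriminant $D$, then $\Lambda_f(p)=\bigl(1+(\frac Dp)\bigr)\log p$ for large $p$. Hence the sum on the right of \eqref{indep} counts patterns of primes in fixed residue classes, and its asymptotic value is known from the work of Green, Tao and Ziegler \cite{GT2,GT3,GTZ}. The error term in \eqref{indep} allows the intervals to shrink. As an example, let
$$
\mathcal P_\theta:=\bigl\{p\,:\ p\mid \nu^2+1\text{ for some }1\le\nu\le p^{1-\theta}\bigr\}.
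$$

\begin{corollary}\label{goldbach}
There is $\theta>0$ such that every sufficiently large integer $N\equiv3\pmod 4$ is a sum of three elements of $\mathcal P_\theta$. For every $k\ge3$ there is $\theta=\theta(k)>0$ such that $\mathcal P_\theta$ contains infinitely many non-trivial arithmetic progressions of length $k$.
\end{corollary}

The existence of long progressions of primes with $\nu/p$ in one fixed interval already follows from \eqref{DFI} and Szemer\'edi's theorem in the primes \cite{GT1}. That argument gives no asymptotic formula and is limited to translation-invariant problems. It also says nothing about $\mathcal P_\theta$, which has only $O(X^{1-\theta}\log X)$ elements up to $X$.

The proof of Theorem \ref{main} uses Vinogradov's method. We first write the Gowers norm as a correlation with a dual function $\Xi$, and then decompose $\Lambda$ and $\mu$ into sums of type I and type II. In \cite{DFI} such sums are estimated by the spectral theory of Poincar\'e series. This requires a smooth weight on the modulus, and $\Xi$ is far from smooth.

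We locate instead the fraction $\nu/m$ in a Farey dissection of small order $L$. This sorts the pairs $(m,\nu)$ into families of about $L^2$ elements, indexed by binary quadratic forms $\Psi$. Within a family, $m$ is a quadratic polynomial in the two Farey denominators, and along a quadratic polynomial $\Xi$ can be removed by the Cauchy--Schwarz inequality. What remains of $\rho_h(mn)$ is a very short exponential sum modulo $n$, which depends on $\Psi$ only through a zero of $\Psi$ on the projective line modulo $n$. These zeros are well spread. We conclude by bounding a high moment of the short sum over the whole projective line.

\subsection{Some remarks}

\noindent\textit{Remark 1.}
Several devices in the proof are known from other settings. The passage from roots to quadratic forms is due to Gauss, and Hooley \cite{Ho} used it to approximate $\nu/m$ by Kloosterman fractions. The combination of H\"older's inequality and Weil's bound in \S\ref{burgess} is that of Burgess \cite{Bu}, and Heath-Brown and Pierce \cite{HBP} showed that it tolerates polynomial phases. The use of a divisor bound to count pairs of forms with a common zero appears in \cite{GM}. Factoring matrices to create a bilinear structure is an idea of Bourgain and Kontorovich \cite{BK}. Dual functions are used as in \cite{GT1}, and Lemma \ref{class} is an explicit case of the anti-uniformity of correlation sequences studied by Frantzikinakis \cite{Fr}.

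\noindent\textit{Remark 2.}
For $f(x)=x^2-b$ and $p\nmid2b$, the Sali\'e sum $\sum_x(\frac xp)e((x+b\overline x)/p)$ equals $\rho_2(p)$ times the quadratic Gauss sum. Thus Theorem \ref{main} gives the Gowers uniformity of Sali\'e sums \textit{as the modulus varies}. For a fixed prime modulus, the Gowers norms of trace functions were estimated by Fouvry, Kowalski and Michel \cite{FKM}. For Gowers uniformity of primes with conditions on their digits, see Menon \cite{Me}.

\noindent\textit{Remark 3.}
Proposition \ref{bilinear} covers sums of type I of level up to $X^{2/3-\eps}$, and sums of type II with a variable between $X^\eps$ and $X^{1/2-\eps}$. The corresponding exponents in \cite{DFI} and \cite{GM}, where there is no twist, are $1/2$ and $1/3$. We have not tried to optimize the saving; the proof gives $\delta(s)=2^{-3\cdot2^s-s-19}$ in Theorem \ref{main}. Theorems \ref{main} and \ref{patterns} use neither the inverse theorem for the Gowers norms nor any information on zeros of $L$-functions.

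\subsection{Notation and convention}\

\noindent$\bullet$ $f(x)=Ax^2+Bx+C$, where $D:=B^2-4AC$ is not a square. We may assume $A>0$. The integer $h$ is non-zero until the end of \S\ref{proof}.

\noindent$\bullet$ $[P,R,S]$ is the form $Px^2+Rxy+Sy^2$, and $F:=[A,B,C]$. All forms have integer coefficients.

\noindent$\bullet$ $e(x)=\exp(2\pi ix)$. The symbol $\E$ denotes an average, $\mathcal C$ is complex conjugation, and $|\omega|$ is the sum of the coordinates of $\omega\in\{0,1\}^s$.

\noindent$\bullet$ $t\ge3$ is a fixed integer, and $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $f$, $t$, $\eps$, and on the parameters $l$ and $\eta$ below.

\noindent$\bullet$ $n\sim N$ means $N<n\le2N$.

\section{Background on Gowers norms}

\subsection{Basic inequalities}
We recall some standard facts (see \cite[Appendix B]{GT2}). On functions supported in $[1,L]$, the quantity $\|\cdot\|_{U^t[L]}$ is a norm, invariant under multiplication by $e(\alpha n)$. For $\bk\in\Z^{t-1}$ put $\Delta_\bk:=\Delta_{k_1}\cdots\Delta_{k_{t-1}}$. For $g$ supported in $[1,L]$ we have
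\begin{equation}\label{square}
\|g\|_{U^t[L]}^{2^t}=L^{-t-1}\sum_{\bk}\Bigl|\sum_n\Delta_\bk g(n)\Bigr|^2.
\end{equation}
We call $\bk$ \textit{proper} if $0<|k_i|<L$ for every $i$. If also $|g|\le1$, then \eqref{square} gives
\begin{equation}\label{proper}
\|g\|_{U^t[L]}^{2^t}\ll L^{-1}+L^{-t}\sum_{\bk\ \mathrm{proper}}\Bigl|\sum_n\Delta_\bk g(n)\Bigr|.
\end{equation}

A function of $\bj=(j_1,\dots,j_t)$ will be called \textit{split} if it is a product $H_1\cdots H_t$, where $|H_i|\le1$ and $H_i$ does not depend on $j_i$. If $G$ and $H$ are defined on a product of $t$ finite sets and $H$ is split, then $t$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\bigl|\E_\bj\, G(\bj)H(\bj)\bigr|^{2^t}\le\E_{\bj^0,\bj^1}\prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}G\bigl(j_1^{\omega_1},\dots,j_t^{\omega_t}\bigr).
\end{equation}
This inequality holds for $t=2$ as well.

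\subsection{The class $\DD_t$}
The following definition isolates the only property of the twist that we need.

\begin{definition}
A function $\Xi:\Z\to\mathbb C$ belongs to $\DD_t$ if, for every $Q\in\Z[x]$ of degree at most $2$, the function $\Xi\bigl(Q(j_1+\dots+j_t)\bigr)$ on $\Z^t$ is a finite convex combination of split functions.
\end{definition}

Such a function is bounded by $1$. The class $\DD_t$ is clearly stable under products, under conjugation, and under the dilations $\Xi(x)\mapsto\Xi(nx)$ for $n\in\Z$.

\begin{lemma}\label{class}
{\rm (a)} If $\phi$ is a real polynomial and $2\deg\phi<t$, then $e(\phi(n))\in\DD_t$.

{\rm (b)} Let $s\ge2$ and $t=2^s-1$. If $g$ has period $q$ and $|g|\le1$, then the dual function
\begin{equation}\label{dual}
\Xi(n)=\E_{\bk\in(\Z/q\Z)^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}\mathcal C^{|\omega|}g(n+\omega\cdot\bk)
\end{equation}
belongs to $\DD_t$.
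\end{lemma}

\begin{proof}
In (a), every monomial of $\phi(Q(j_1+\dots+j_t))$ omits one of the variables.

For (b), index the $t$ variables as $j_\omega$, with $\omega\ne0$. Write $Q(\sum j_\omega)$ as a sum of monomials $\mathfrak m(\bj)$ with integer coefficients. Each of them involves at most two variables. For each $\mathfrak m$ there is $\bv_{\mathfrak m}\in\Z^s$ such that $\omega\cdot\bv_{\mathfrak m}=1$ whenever $j_\omega$ occurs in $\mathfrak m$. Indeed, if $\omega$ and $\omega'$ have a common non-zero coordinate, take the corresponding basis vector. Otherwise take the sum of two basis vectors, one from the support of each.

In \eqref{dual}, put $n=Q(\sum j_\omega)$ and replace $\bk$ by $\bk-\sum_{\mathfrak m}\mathfrak m(\bj)\bv_{\mathfrak m}$. The argument of the factor indexed by $\omega$ becomes
$$
\omega\cdot\bk+\sum_{\mathfrak m}(1-\omega\cdot\bv_{\mathfrak m})\,\mathfrak m(\bj),
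$$
which does not depend on $j_\omega$. So the product is split for every $\bk$.
\end{proof}

\begin{lemma}\label{remove}
Let $\Xi\in\DD_t$, let $Q\in\Z[x]$ have degree at most $2$, and let $g$ be supported in $[1,L]$. For every interval $J$ and all integers $q\ge1$ and $d_0$, we have
$$
\sum_{j\in J}g(qj+d_0)\,\Xi\bigl(Q(j)\bigr)\ll L\log(2L)\,\|g\|_{U^t[L]}.
$$
\end{lemma}

\begin{proof}
After shortening $J$ and translating $j$, we may assume that both $J$ and the progression $\mathcal A=qJ+d_0$ lie in $[1,L]$. Put $G(j)=g(qj+d_0)1_J(j)$. The Fourier transform of $1_{\mathcal A}$ has $L^1$-norm $O(\log2L)$, whence
$$
\|G\|_{U^t[L]}=\|g1_{\mathcal A}\|_{U^t[L]}\ll\log(2L)\,\|g\|_{U^t[L]}.
$$
The sum in the lemma equals
$$
(t+1)L\ \E_{-tL<j_1\le L}\ \E_{1\le j_2,\dots,j_t\le L}\ G(j_1+\dots+j_t)\,\Xi\bigl(Q(j_1+\dots+j_t)\bigr).
$$
We apply \eqref{box} to each split function in the convex combination. On the right of \eqref{box}, the sum over $j_1^0$ and $j_1^1$ is $|\sum_j\Delta_\bk G(j)|^2$, where $\bk=(j_i^1-j_i^0)_{2\le i\le t}$. Each $\bk$ arises at most $L^{t-1}$ times. By \eqref{square}, the average above is therefore at most $\|G\|_{U^t[L]}$ in absolute value.
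\end{proof}

\section{Roots and quadratic forms}

\subsection{Zeros on the projective line}
Let $\PP_n:=\PP^1(\Z/n\Z)$. The group ${\rm SL}(2,\Z)$ acts on it through column vectors, and $|\PP_n|\ll n^{1+\eps}$. For $T\ge1$, let $\QQ(T)$ be the set of forms of discriminant $D$ whose coefficients are at most $T$ in absolute value.

\begin{lemma}\label{forms}
{\rm (a)} There are $O(T^{1+\eps})$ forms $[P,R,S]$ of discriminant $D$ with $|R|\le T$.

{\rm (b)} A form of discriminant $D$ has $O(n^\eps)$ zeros in $\PP_n$. In particular, $|\RR(n)|\ll n^\eps$.

{\rm (c)} If $\Psi,\Psi'\in\QQ(T)$ and $\Psi'\ne\pm\Psi$, there are $O(T^\eps)$ pairs $(n,y)$ such that $y\in\PP_n$ is a zero of both forms.
\end{lemma}

\begin{proof}
Part (a) follows from $4PS=R^2-D\neq0$ and the divisor bound.

In (b), the number of zeros depends only on the class of the form, and there are finitely many classes. It is multiplicative in $n$. It is bounded on prime powers, by Hensel's lemma applied to the separable polynomials obtained by setting one variable equal to $1$.

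In (c), the forms are irreducible and not proportional, so their resultant $\mathfrak r$ is a non-zero integer of size $O(T^4)$. Both $\mathfrak r x^3$ and $\mathfrak r y^3$ lie in the ideal $(\Psi,\Psi')$ of $\Z[x,y]$. A common zero in $\PP_n$ therefore forces $n\mid\mathfrak r$, and we conclude by (b).
\end{proof}

To $m\ge1$ and $\nu\in\RR(m)$ we attach the form of discriminant $D$
$$
\Phi_{m,\nu}(x,y):=\frac1mF(mx+\nu y,y)=\Bigl[Am,\ 2A\nu+B,\ \frac{f(\nu)}m\Bigr].
$$
Define $K_n$ on $\PP_n$ by $K_n(y)=e(hj/n)$ if $y=(j:1)$, and $K_n(y)=0$ if $y$ is not of this shape. Put
$$
W_n(m,\nu):=\sum_{\substack{y\in\PP_n\\ \Phi_{m,\nu}(y)=0}}K_n(y).
$$
Then $W_1=1$ and $W_n\ll n^\eps$. The elements of $\RR(mn)$ are the integers $\nu+mj$ with $\nu\in\RR(m)$, $0\le j<n$ and $n\mid\Phi_{m,\nu}(j,1)$. Hence, without any coprimality condition,
\begin{equation}\label{lift}
\rho_h(mn)=\sum_{\nu\in\RR(m)}e\Bigl(\frac{h\nu}{mn}\Bigr)W_n(m,\nu)
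=\sum_{\nu\in\RR(m)}W_n(m,\nu)+O\Bigl(\frac{|h|(mn)^\eps}n\Bigr).
\end{equation}

\subsection{The Farey dissection}
Let $L\ge1$ be an integer. If $a/c<b/d$ run over the pairs of consecutive Farey fractions of order $L$ in $[0,1]$, then $bc-ad=1$, and $(c,d)$ runs exactly once over
$$
\FF:=\{(c,d)\,:\ 1\le c,d\le L,\ c+d>L,\ \gcd(c,d)=1\}.
$$
We regard $a$ and $b$ as functions of $(c,d)\in\FF$, and put
$$
\gamma_{c,d}:=\begin{pmatrix}-a&-b\\ c&d\end{pmatrix}\in{\rm SL}(2,\Z).
$$
Given $m\ge 1$ and $\nu\in\RR(m)$, there is a unique $(c,d)\in\FF$ with $a/c\le\nu/m<b/d$. We set $\Psi:=\Phi_{m,\nu}\circ\gamma_{c,d}$ and call $(\Psi,c,d)$ the \textit{triple} of $(m,\nu)$. In terms of this triple,
\begin{equation}\label{Wtriple}
W_n(m,\nu)=\sum_{\substack{y\in\PP_n\\ \Psi(y)=0}}K_n(\gamma_{c,d}\,y).
\end{equation}

\begin{lemma}\label{bijection}
Let $\Psi=[P,R,S]$ have discriminant $D$ and let $(c,d)\in\FF$. Define $u$ and $v$ by
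\begin{equation}\label{uv}
2Au=2Pd-(R+B)c,\qquad 2Av=2Sc-(R-B)d.
\end{equation}
Then $(\Psi,c,d)$ is the triple of some $(m,\nu)$ if and only if $u$ and $v$ are integers with $u\ge0$ and $v>0$. In that case $(m,\nu)$ is unique, and
\begin{equation}\label{mPS}
m=du+cv=\frac{\Psi(d,-c)}A,\qquad P=\frac{F(u,c)}m,\qquad S=\frac{F(-v,d)}m.
\end{equation}
\end{lemma}

\begin{proof}
Define rational numbers $m$ and $\nu$ by writing
$$
\Psi\circ\gamma_{c,d}^{-1}=\Psi(dx+by,-cx-ay)=[Am,\ 2A\nu+B,\ w],
$$
that is,
$$
Am=Pd^2-Rcd+Sc^2,\qquad 2A\nu+B=2Pbd-R(ad+bc)+2Sac.
$$
This is the only possible pair $(m,\nu)$. Using $bc-ad=1$, we find $u=c\nu-am$ and $v=bm-d\nu$, or equivalently $m=du+cv$ and $\nu=bu+av$. So the conditions on $u$ and $v$ say precisely that $m$ and $\nu$ are integers with $m\ge1$ and $a/c\le\nu/m<b/d$. Comparing discriminants gives $mw=f(\nu)$, so that then $\nu\in\RR(m)$ and $\Psi\circ\gamma_{c,d}^{-1}=\Phi_{m,\nu}$. Finally, $\Psi(x,y)=F(ux-vy,cx+dy)/m$, which gives $P$ and $S$.
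\end{proof}

We can now eliminate the twist from any sum over the roots.

\begin{lemma}\label{reduction}
Let $1\le L\le M^{1/2}$ and $1\le Z\le M$. Let $W(m,\nu)$ be complex numbers of absolute value at most $W^*$. For each form $\Psi$ of discriminant $D$ and each $c\le L$, let $w_{\Psi,c}(d)$ be a function which vanishes unless $(c,d)\in\FF$, and which equals $W(m,\nu)$ whenever $(\Psi,c,d)$ is the triple of $(m,\nu)$. Then, for every interval $I\subset(M,2M]$ and every $\Xi\in\DD_t$, we have
$$
\sum_{m\in I}\Xi(m)\sum_{\nu\in\RR(m)}W(m,\nu)\ll \frac{W^*M^{1+\eps}}Z+LM^\eps\sum_{\Psi\in\QQ(T)}\ \sum_{c\le L}\|w_{\Psi,c}\|_{U^t[L]},
$$
where $T=C_fMZ^2L^{-2}$ and $C_f\ge1$ depends only on $f$.
\end{lemma}

\begin{proof}
We sum over the triples. By \eqref{mPS} and $cd\le M$, we have $0\le u,c\le 2M/d$ and $0\le v,d\le 2M/c$. Since $R^2=D+4PS$, it follows that
\begin{equation}\label{sizes}
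P\ll M/d^2,\qquad S\ll M/c^2,\qquad R\ll M/(cd).
\end{equation}

Consider first the triples with $\min(c,d)\le L/Z$, say with $c\le d$. For each $c$ there are at most $c$ values of $d$, all larger than $L/2$. By \eqref{sizes} and Lemma \ref{forms}(a), the number of these triples is
$$
\ll\sum_{c\le L/Z}c\cdot\frac{M^{1+\eps}}{cL}\le\frac{M^{1+\eps}}Z.
$$

For the other triples, \eqref{sizes} shows that $\Psi\in\QQ(T)$. Fix $\Psi$ and $c>L/Z$. The condition $(c,d)\in\FF$ is already contained in $w_{\Psi,c}$. By Lemma \ref{bijection}, the remaining conditions on $d$ are
$$
L/Z<d\le L,\qquad u,v\in\Z,\qquad u\ge0,\qquad v>0,\qquad \Psi(d,-c)/A\in I.
$$
By \eqref{uv}, they define a disjoint union of $O(1)$ progressions $\{2Aj+d_0: j\in J\}$, with $J$ an interval. On each of them
$$
m=\frac{\Psi(2Aj+d_0,-c)}A=4APj^2+(4Pd_0-2Rc)j+\frac{\Psi(d_0,-c)}A.
$$
The last term is an integer, because \eqref{uv} implies $\Psi(d,-c)/A=du+cv$ for every $d$. Lemma \ref{remove} now applies to each progression.
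\end{proof}

\section{Moments of short exponential sums}

\subsection{Weil's bound}
Let $E$ be a set of $O(1)$ integers, and let $(\kappa_x)_{x\in E}$ be integers, not all zero. Choose $x_0\in E$ with $\kappa_{x_0}\ne0$, and put
$$
\mathcal N:=\kappa_{x_0}\prod_{x\in E,\ x\ne x_0}(x-x_0).
$$
If $p\nmid\xi\mathcal N$, the rational function $\xi\sum_x\kappa_x(z+x)^{-1}+\xi'z$ over $\mathbb F_p$ has a simple pole at $-x_0$. Weil's bound (see \cite[Theorem 2]{MM}) then gives, for every $\xi'$,
\begin{equation}\label{weil}
\sum_{\substack{z\bmod p\\ p\nmid z+x\ (x\in E)}}e\Bigl(\frac1p\Bigl(\xi\sum_{x\in E}\kappa_x\,\overline{z+x}+\xi'z\Bigr)\Bigr)\ll p^{1/2},
\end{equation}
where the bar denotes the inverse modulo $p$.

For the remaining primes, and for higher prime powers, the trivial bound will suffice. Given an integer $H\ne0$, let $n_H$ be the quotient of $n$ by the product of the primes $p$ with $p\,\|\,n$ and $p\nmid H$. Then $n_H=n'n''$, with $n'$ squarefull and $n''\mid H$. Hence
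\begin{equation}\label{average}
\sum_{n\le N}(nn_H)^{1/2}\le N^{3/2}\sum_{\substack{n'\le N\\ \text{squarefull}}}\ \sum_{n''\mid H}(n'n'')^{-1/2}\ll N^{3/2}(N|H|)^\eps.
\end{equation}

\begin{lemma}\label{kloos}
Let $w_c(d)=e(ha/c)$ if $(c,d)\in\FF$, and $w_c(d)=0$ otherwise. For every proper $\bk$ we have
$$
\sum_{c\le L}\Bigl|\sum_d\Delta_\bk w_c(d)\Bigr|\ll L^{3/2}(L|h|)^\eps.
$$
\end{lemma}

\begin{proof}
Let $E=\{\omega\cdot\bk:\omega\in\{0,1\}^{t-1}\}$, and define $\kappa_x$ by the identity of Laurent polynomials $\sum_x\kappa_xV^x=\prod_i(1-V^{k_i})$. The $\kappa_x$ are not all zero, since $\bk$ is proper. As $ad\equiv-1\pmod c$, the inner sum is
$$
\sum_d e\Bigl(-\frac hc\sum_{x\in E}\kappa_x\,\overline{d+x}\Bigr),
$$
where $d$ runs over at most $c$ consecutive integers, subject to $\gcd(d+x,c)=1$ for all $x\in E$. We complete the sum and factor it by the Chinese remainder theorem. By \eqref{weil}, it is $\ll c^\eps(cc_H)^{1/2}$ with $H=h\mathcal N$. Since $\mathcal N\ll L^{O(1)}$, the lemma follows from \eqref{average}.
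\end{proof}

\subsection{Moments over the projective line}
Let $N_1,N_2\ge1$ and $N=N_1N_2$. We denote by $\by=(n_1,y_1,n_2,y_2)$ a quadruple with $n_i\le N_i$ and $y_i\in\PP_{n_i}$. Put
$$
g_{\by,c}(d):=K_{n_1}(\gamma_{c,d}\,y_1)\,\overline{K_{n_2}(\gamma_{c,d}\,y_2)}
$$
if $(c,d)\in\FF$, and $g_{\by,c}(d):=0$ otherwise.

\begin{lemma}\label{moment}
For every $c\le L$, every proper $\bk$ and every integer $l\ge1$, we have
$$
\sum_\by\Bigl|\sum_d\Delta_\bk g_{\by,c}(d)\Bigr|^{2l}\ll\bigl(N^2L^l+N^{3/2}L^{2l}\bigr)(NL|h|)^\eps.
$$
\end{lemma}

\begin{proof}
Expand the power as a sum over $d_1,\dots,d_{2l}\in[1,L]$. There are $O(L^l)$ tuples in which $(d_{l+1},\dots,d_{2l})$ is a permutation of $(d_1,\dots,d_l)$, and each contributes $O(N^{2+\eps})$.

Fix any other tuple, and let $E$ be the set of the integers $d_i+\omega\cdot\bk$. We may assume that $(c,x)\in\FF$ for all $x\in E$, since otherwise the tuple contributes nothing. Define $\kappa_x$ by
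$$
\sum_{x\in E}\kappa_xV^x=\Bigl(\sum_{i\le l}V^{d_i}-\sum_{i>l}V^{d_i}\Bigr)\prod_{i=1}^{t-1}(1-V^{k_i}).
$$
This Laurent polynomial is not zero. The contribution of the tuple is
$$
\sum_{n_1\le N_1}\mathcal S(n_1)\sum_{n_2\le N_2}\overline{\mathcal S(n_2)},\qquad
\mathcal S(n):=\sum_{y}\ \prod_{x\in E}K_n(\gamma_{c,x}\,y)^{\kappa_x},
$$
where $y$ runs over the points of $\PP_n$ at which no $K_n(\gamma_{c,x}\,y)$ vanishes.

By the Chinese remainder theorem, $\mathcal S(n)$ is a product of sums of the same shape modulo the prime powers exactly dividing $n$, with $h$ multiplied by a unit. Put $H=ch\mathcal N$, and let $p\,\|\,n$ with $p\nmid H$. All points of $\PP_p$ but one are of the form $y=(z:c)$. If $a$ and $b$ are the numerators attached to $(c,x)$, then $bc=ax+1$, so that
$$
\gamma_{c,x}\,y=\bigl(-a(z+x)-1:c(z+x)\bigr)=\bigl(-a\overline c-\overline{c}\,\overline{(z+x)}:1\bigr)
$$
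when $p\nmid z+x$. The term $a\overline c$ does not depend on $z$. By \eqref{weil}, the factor at $p$ is $O(p^{1/2})$. Bounding the other factors trivially, we obtain $\mathcal S(n)\ll n^\eps(nn_H)^{1/2}$. By \eqref{average}, the tuple contributes $O(N^{3/2}(NL|h|)^\eps)$.
\end{proof}

\section{Twisted sums over the roots}

\subsection{Statements of the propositions}
We need two estimates. In the first, the oscillation takes place modulo the Farey denominator. In the second, it takes place modulo $n_1$ and $n_2$.

\begin{proposition}\label{linear}
Let $\delta_0=2^{-t-4}$. Uniformly for $Y\le X$, $1\le|h|\le X^{1/8}$ and $\Xi\in\DD_t$, we have
$$
\sum_{m\le Y}\rho_h(m)\,\Xi(m)\ll X^{1-\delta_0}.
$$
\end{proposition}

\begin{proposition}\label{bilinear}
Let $0<\eta<1$, $l=\lceil8/\eta\rceil$ and $\delta_1=2^{-t-5}\eta/l$. Suppose that $N_1,N_2\ge1$, $M^\eta\le N_1N_2\le M^{2-\eta}$ and $1\le|h|\le M$. Then
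\begin{equation}\label{bil}
\sum_{n_1\le N_1}\sum_{n_2\le N_2}\sup_{I,\,\Xi}\ \Bigl|\sum_{m\in I}\Xi(m)\sum_{\nu\in\RR(m)}W_{n_1}(m,\nu)\overline{W_{n_2}(m,\nu)}\Bigr|\ll N_1N_2M^{1-\delta_1},
\end{equation}
the supremum being taken over the intervals $I\subset(M,2M]$ and over $\Xi\in\DD_t$.
\end{proposition}

\subsection{Proof of Proposition \ref{linear}}
The terms with $m\le X^{1/2}$ are negligible, so it suffices to treat $m\in I\subset(M,2M]$ with $X^{1/2}\le M\le X$. Take $L=\lfloor M^{1/2}\rfloor$. Since $0\le\nu/m-a/c<1/(cd)\le1/L$, we have
$$
e(h\nu/m)=e(ha/c)+O(M^{-1/4}).
$$
We apply Lemma \ref{reduction} with $W(m,\nu)=e(ha/c)$ and $w_{\Psi,c}=w_c$. By \eqref{proper} and Lemma \ref{kloos}, we have $\sum_{c\le L}\|w_c\|_{U^t[L]}^{2^t}\ll L^{1/2+\eps}$. H\"older's inequality then gives
$$
\sum_{c\le L}\|w_c\|_{U^t[L]}\ll LM^{-2^{-t-2}+\eps}.
$$
Since $|\QQ(T)|\ll M^{1+\eps}Z^2L^{-2}$, we obtain
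$$
\sum_{m\in I}\rho_h(m)\,\Xi(m)\ll M^{1+\eps}\bigl(M^{-1/4}+Z^{-1}+Z^2M^{-2^{-t-2}}\bigr).
$$
The choice $Z=M^{2^{-t}/12}$ proves the proposition.\qed

\subsection{Proof of Proposition \ref{bilinear}}\label{burgess}
Put $N=N_1N_2$, and take
$$
L=\lfloor M^{\eta/8}\rfloor,\qquad Z=M^{4\delta_1/3},\qquad T=C_fMZ^2L^{-2}.
$$
Let $\lambda(\by)$ be the number of $\Psi\in\QQ(T)$ which vanish at both $y_1\in\PP_{n_1}$ and $y_2\in\PP_{n_2}$. For given $n_1$ and $n_2$, formula \eqref{Wtriple} allows us to apply Lemma \ref{reduction} with
$$
w_{\Psi,c}=\sum_{\Psi(y_1)=0}\ \sum_{\Psi(y_2)=0}g_{\by,c}.
$$
The resulting bound does not depend on $I$ or $\Xi$. By the triangle inequality, the left side of \eqref{bil} is
\begin{equation}\label{step1}
\ll \frac{NM^{1+\eps}}Z+LM^\eps\sum_{c\le L}\sum_\by\lambda(\by)\,\|g_{\by,c}\|_{U^t[L]}.
\end{equation}

By Lemma \ref{forms} we have
\begin{equation}\label{energy}
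\sum_\by\lambda(\by)\ll NTM^\eps,\qquad \sum_\by\lambda(\by)^2\ll(NT+T^2)M^\eps.
\end{equation}
In the second sum, the pairs of forms with $\Psi'=\pm\Psi$ give the term $NT$. Every other pair is counted by $O(M^\eps)$ quadruples $\by$, by part (c) of that lemma.

Fix $c$ and a proper $\bk$, and write $\Sigma(\by)=|\sum_d\Delta_\bk g_{\by,c}(d)|$. Since $L^l\gg M\ge N^{1/2}$, Lemma \ref{moment} gives $\sum_\by\Sigma(\by)^{2l}\ll N^{3/2}L^{2l}M^\eps$. By H\"older's inequality and \eqref{energy},
\begin{align*}
\sum_\by\lambda(\by)\Sigma(\by)
&\le\Bigl(\sum_\by\lambda(\by)\Bigr)^{1-\frac1l}\Bigl(\sum_\by\lambda(\by)^2\Bigr)^{\frac1{2l}}\Bigl(\sum_\by\Sigma(\by)^{2l}\Bigr)^{\frac1{2l}}\\
&\ll NTLM^\eps\Bigl(\frac{N^{1/2}}T+\frac1{N^{1/2}}\Bigr)^{\frac1{2l}}\\
&\ll NTLM^{-\frac{\eta}{8l}+\eps}.
\end{align*}
In the last line we used $T\ge M^{1-\eta/4}$ and $M^\eta\le N\le M^{2-\eta}$. We sum over the $O(L^{t-1})$ proper $\bk$ and use \eqref{proper} to get
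$$
\sum_\by\lambda(\by)\,\|g_{\by,c}\|_{U^t[L]}^{2^t}\ll NTM^{-\frac{\eta}{8l}+\eps}.
$$
Since $\eta/(8l)=2^t\cdot4\delta_1$, another application of H\"older's inequality gives
$$
\sum_\by\lambda(\by)\,\|g_{\by,c}\|_{U^t[L]}\ll NTM^{-4\delta_1+\eps}.
$$
Thus \eqref{step1} is $\ll NM^{1+\eps}(Z^{-1}+Z^2M^{-4\delta_1})\ll NM^{1-4\delta_1/3+\eps}$, which proves \eqref{bil}.\qed

\section{The proof of Theorem \ref{main}}\label{proof}

We shall deduce Theorem \ref{main} and Corollary \ref{phases} from the following estimate.

\begin{theorem}\label{twist}
Let $\delta_2=2^{-3t-21}$. Uniformly for $Y\le X$, $1\le|h|\le X^{\delta_2}$ and $\Xi\in\DD_t$, we have
$$
\sum_{n\le Y}\Lambda(n)\rho_h(n)\,\Xi(n)\ll X^{1-\delta_2},\qquad
\sum_{n\le Y}\mu(n)\rho_h(n)\,\Xi(n)\ll X^{1-\delta_2}.
$$
\end{theorem}

We may assume that $X$ is large. We use Proposition \ref{bilinear} with $\eta=\delta_0/2=2^{-t-5}$. Then $\delta_1=2^{-3t-18}=8\delta_2$ and $|h|\le X^{\eta/2}$.

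\subsection{Initial steps}
Let $\mu_z$ be the restriction of $\mu$ to the integers up to $z=X^{1/3}$. Heath-Brown's identity \cite{HB} states that
$$
\mu(n)=\sum_{j=1}^3(-1)^{j-1}\binom3j\bigl(\mu_z^{*j}*1^{*(j-1)}\bigr)(n)\qquad(n\le X),
$$
and we have $\Lambda=\mu*\log$. So each sum in Theorem \ref{twist} is a combination of $O(\log^6X)$ sums over at most six variables $x_i\sim X_i$, with $\prod x_i\le Y$. Each variable carries one of the coefficients $\mu_z$, $1$, $\log$. The sums with $\prod X_i\le X^{9/10}$ are $O(X^{9/10+\eps})$, and we discard them.

Suppose that some $X_i$ exceeds $X^{2/5}$. The coefficient of $x_i$ is then $1$ or $\log$. After partial summation and a dyadic subdivision, and at the cost of a factor $X^\eps$, we are left with a sum of type I,
$$
T_1=\sum_{n\sim N}\Bigl|\sum_{m\in I_n}\rho_h(mn)\,\Xi(mn)\Bigr|,\qquad M\ge X^{2/5},\quad MN\le X,
$$
where the $I_n\subset(M,2M]\cap[1,X/n]$ are intervals.

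Otherwise, some subproduct of the $X_i$ lies in $(X^{1/5},X^{2/5}]$. Indeed, either one of the $X_i$ exceeds $X^{1/5}$, or we take the shortest initial product which does. At the same cost, we are left with a sum of type II,
$$
T_2=\sum_{m\sim M}\ \sum_{\substack{n\sim N\\ mn\le Y}}\alpha_m\beta_n\,\rho_h(mn)\,\Xi(mn),
$$
where $|\alpha_m|,|\beta_n|\le1$, $X^{1/5}\le N\le 64X^{2/5}$, $M\ge X^{1/2}$ and $MN\le X$.

\subsection{Type I sums}
First let $N\le X^\eta$. Put $x=mn$, and detect the condition $n\mid x$ by averaging $e(jx/n)$ over $j\bmod n$. The function $\Xi(x)e(jx/n)$ belongs to $\DD_t$ by Lemma \ref{class}(a). By Proposition \ref{linear}, each inner sum is $O(X^{1-\delta_0})$, so $T_1\ll X^{1-\eta}$.

Now let $N>X^\eta$. Then $M^\eta\le2N\le2M^{3/2}\le M^{2-\eta}$. We insert \eqref{lift} and apply Proposition \ref{bilinear} with $N_1=2N$ and $N_2=1$, noting that $m\mapsto\Xi(mn)$ belongs to $\DD_t$. This gives
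$$
T_1\ll X^{1-\eta/2+\eps}+NM^{1-\delta_1}.
$$
In both cases,
\begin{equation}\label{type1}
T_1\ll X^{1-2\delta_1/5}.
\end{equation}

\subsection{Type II sums}
By \eqref{lift}, we have $T_2=T_2'+O(X^{1-\eta/2+\eps})$, where
$$
T_2'=\sum_{m\sim M}\alpha_m\sum_{\nu\in\RR(m)}\ \sum_{\substack{n\sim N\\ mn\le Y}}\beta_n\,\Xi(mn)\,W_n(m,\nu).
$$
We apply the Cauchy--Schwarz inequality to the sum over the pairs $(m,\nu)$, and expand the square:
$$
|T_2'|^2\ll M^{1+\eps}\sum_{n_1,n_2\sim N}\Bigl|\sum_{m}\Xi(mn_1)\overline{\Xi(mn_2)}\sum_{\nu\in\RR(m)}W_{n_1}(m,\nu)\overline{W_{n_2}(m,\nu)}\Bigr|.
$$
Here $m$ runs over the interval $M<m\le\min(2M,Y/n_1,Y/n_2)$. The function $m\mapsto\Xi(mn_1)\overline{\Xi(mn_2)}$ belongs to $\DD_t$, and $M^\eta\le4N^2\ll M^{8/5}$. Proposition \ref{bilinear}, with $N_1=N_2=2N$, gives $|T_2'|^2\ll N^2M^{2-\delta_1+\eps}$. Hence
\begin{equation}\label{type2}
T_2\ll X^{1-\delta_1/4+\eps}.
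\end{equation}
The bounds \eqref{type1} and \eqref{type2} prove Theorem \ref{twist}.

\subsection{The finishing touches}
Corollary \ref{phases} follows from Theorem \ref{twist} with $t=2k+1$, Lemma \ref{class}(a) and partial summation.

For Theorem \ref{main}, take $t=2^s-1$. Let $G=1+\max_{n\le X}|\Lambda(n)\rho_h(n)|$, so that $G\ll X^\eps$. Let $g$ be the function of period $q=2X$ which equals $\Lambda\rho_h/G$ on $[1,X]$ and vanishes on $(X,2X]$, and let $\Xi$ be its dual function \eqref{dual}. For integers in $[1,X]$, a congruence $n_1+n_2\equiv n_3+n_4\pmod q$ is an equality. Hence the parallelepipeds modulo $q$ with vertices in $[1,X]$ are exactly those in $\Z$, and
$$
X^{s+1}\|g\|_{U^s[X]}^{2^s}=q^s\sum_{n\le X}g(n)\,\Xi(n).
$$
By Lemma \ref{class}(b) and Theorem \ref{twist}, the right side is $O(X^{s+1-\delta_2})$. Therefore
$$
\|\Lambda\rho_h\|_{U^s[X]}\ll X^{-2^{-s}\delta_2+\eps}.
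$$
The same argument applies to $\mu$. This proves Theorem \ref{main} with $\delta=2^{-s-1}\delta_2$.\qed

\section{Linear equations in primes}

\subsection{Proof of Theorem \ref{patterns}}
Let $\delta'$ be the exponent of Theorem \ref{main} for $s=k$, and write $\psi_i=\ell_i+b_i$. Choose an integer $Y$ with $X\le Y\ll X$ such that $|\psi_i|\le Y$ on $[-X,X]^r$, and a prime $q$ with $2Y<q\le4Y$. We may assume $X$ so large that the $\ell_i$ are non-zero and pairwise non-proportional modulo $q$.

Let $\mathbf h\in\Z^k$ be non-zero, with $|h_i|\le X^{\delta'}$, and suppose for instance that $h_1\ne0$. Let $g_i$ be the function modulo $q$ which equals $\Lambda\rho_{h_i}$ on $[1,Y]$ and vanishes on the other classes, the Weyl sum being formed with $f_i$. We claim that
\begin{equation}\label{neumann}
\sum_{\bn\bmod q}e\Bigl(\frac{\boldsymbol\xi\cdot\bn}q\Bigr)\prod_{i=1}^kg_i\bigl(\psi_i(\bn)\bigr)\ll X^{r-\delta'+\eps}
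\end{equation}
for every $\boldsymbol\xi\in\Z^r$.

To see this, choose $\bv_1,\dots,\bv_k\in\mathbb F_q^r$ with $\ell_1(\bv_i)=1$ for all $i$, and $\ell_i(\bv_i)=0$ for $i\ge2$. Replace $\bn$ by $\bn+\sum j_i\bv_i$, and average over $\bj\in\mathbb F_q^k$. For $i\ge2$, the factor $g_i$ is $O(X^\eps)$ and does not depend on $j_i$. The character is a product of functions of one variable each, so it is split. The remaining factor is $g_1(\psi_1(\bn)+j_1+\dots+j_k)$. By \eqref{box} and the inequality $q>2Y$, the average over $\bj$ is $\ll X^\eps\|\Lambda\rho_{h_1}\|_{U^k[Y]}$ for every $\bn$. Theorem \ref{main} now gives \eqref{neumann}.

The Fourier coefficients modulo $q$ of the indicator function of a cube have absolute sum $O(\log^rX)$. So the sum of $\prod g_i(\psi_i(\bn))$ over any cube in $[-X,X]^r$ is also $O(X^{r-\delta'+\eps})$. Put $\sigma=\delta'/(r+1)$, and tile the space by cubes of side $X^{1-\sigma}$. There are $O(X^{r\sigma})$ cubes inside $\mathcal K$. By convexity, the cubes meeting the boundary of $\mathcal K$ contain $O(X^{r-\sigma})$ integer points. Hence
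\begin{equation}\label{weyl}
\sum_{\bn\in\mathcal K\cap\Z^r}\ \prod_{i=1}^kg_i\bigl(\psi_i(\bn)\bigr)\ll X^{r-\sigma+\eps}.
\end{equation}

For each $\bn\in\mathcal K\cap\Z^r$ with all $\psi_i(\bn)>0$, and each choice of roots $\nu_i$ of $f_i$ modulo $\psi_i(\bn)$, place the mass $\prod_i\Lambda(\psi_i(\bn))$ at the point $(\nu_i/\psi_i(\bn))_{i\le k}$ of $[0,1)^k$. The left side of \eqref{indep} is the mass of $I_1\times\dots\times I_k$. The sum on its right side is the total mass, which is $O(X^{r+\eps})$. The sums \eqref{weyl} are the Fourier coefficients of this measure. The Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}, with frequencies up to $X^{\delta'}$, gives \eqref{indep} with the error term $O(X^{r-\sigma+\eps})$.\qed

\subsection{Proof of Corollary \ref{goldbach}}
Take $f_i(x)=x^2+1$ and $I_i=[0,X^{-\theta}]$. For the first assertion, take $k=3$, $X=N$, the forms $n_1$, $n_2$, $N-n_1-n_2$, and $\mathcal K=[1,N]^2$. For the second, take the forms $n_1+in_2$ with $0\le i<k$, on the set defined by $n_1,n_2\ge1$ and $n_1+(k-1)n_2\le X$.

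We have $\Lambda_{f_i}(p)=2\log p$ for $p\equiv1\pmod4$. So, for large $X$, the sum on the right of \eqref{indep} is $\gg X^2$. This is Vinogradov's theorem for primes congruent to $1$ modulo $4$ in the first case, and the theorem of Green and Tao \cite{GT1} for these primes in the second. If $k\theta<\min(\delta,1/2)$, the left side of \eqref{indep} is therefore $\gg X^{2-k\theta}$, while proper prime powers contribute only $O(X^{3/2+\eps})$ to it. Every prime occurring in the remaining terms divides some $\nu^2+1$ with $1\le\nu\le pX^{-\theta}\le p^{1-\theta}$, and so belongs to $\mathcal P_\theta$.\qed

\end{document}
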